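\documentclass[11pt]{amsart}
\usepackage[margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{On the classification of $C^0$-generic recurrent dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $M'$ be closed smooth manifolds of dimension at least $29$. We prove that $C^0$-generic homeomorphisms (resp.\ continuous self-maps) of $M$ and $M'$ are topologically conjugate on their chain recurrent sets if and only if they have the same periods. Hence there are only countably many generic conjugacy types, and exactly one of them has a fixed point. For nearby generic maps, the conjugacy can be taken close to the identity. As an application, every periodic orbit of a generic map is a chain component.
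\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ stands for a closed smooth manifold with a Riemannian distance $d$. The space of its continuous self-maps (resp.\ homeomorphisms), with the $C^0$-topology, is written $\cC(M)$ (resp.\ $\cH(M)$). We treat the two spaces in parallel: the letter $\cF$ means either $\cC$ or $\cH$, the choice being fixed once and for all. For a map $f$, let $CR(f)$ be its chain recurrent set, and let
\[
\cP(f)=\{n\ge1\colon f^n\text{ has a fixed point}\}.
\]
Our main result says that in high dimensions, $\cP(f)$ is a complete invariant of the generic recurrent dynamics.

\begin{thm}\label{main}
To every closed smooth manifold $M$ with $\dim M\ge29$, one can assign a residual subset $\cR(M)$ of $\cF(M)$ so that the following holds. For any two such manifolds $M$, $M'$ and any $f\in\cR(M)$, $g\in\cR(M')$, the restrictions $f|_{CR(f)}$ and $g|_{CR(g)}$ are topologically conjugate if and only if $\cP(f)=\cP(g)$.
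\end{thm}

The two manifolds need not have the same dimension. In particular, all generic maps with a fixed point have one and the same dynamics on their chain recurrent sets. This covers the generic elements of $\cF(\R P^{30})$, and those of every homotopy class with non-zero Lefschetz number. The proof shows that $\cP(f)$ is always the set of periods of a subshift of finite type (SFT), so there are only countably many conjugacy types. Infinitely many occur, for instance near a minimal translation of a torus. We also obtain a form of $\Omega$-stability inside the residual set.

\begin{thm}\label{stable}
Let $\dim M\ge29$, $f\in\cR(M)$, and $\epsilon>0$. For every $g\in\cR(M)$ close enough to $f$, there is a homeomorphism $h\colon CR(f)\to CR(g)$ such that $h\circ f=g\circ h$ and $d(h(x),x)<\epsilon$ for all $x\in CR(f)$.
\end{thm}

Let us compare these theorems with earlier work. Many individual properties of a generic $f\in\cF(M)$ are known. It has infinite topological entropy if $\dim M>1$ \cite{Y}, it has the shadowing property \cite{MO,PP}, and $CR(f)$ is zero-dimensional \cite{AHK,KOU}. The memoir of Akin, Hurley, and Kennedy \cite{AHK} describes the attractors and chain components of generic homeomorphisms in detail. Kawaguchi \cite{Ka} used a theorem of Good and Meddaugh \cite{GM} to express $f|_{CR(f)}$ as an inverse limit of SFTs, and deduced that distributional chaos of type 1 is generic. Our starting point is the question of which inverse limits arise in this way.

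Classification results are known when the phase space is a Cantor set. Kechris and Rosendal \cite{KR} proved that its homeomorphism group has a residual conjugacy class (see also \cite{AGW,Hoc}), and Bernardes and Darji \cite{BD} proved the analogue for continuous maps. Those systems have zero entropy and no periodic points. On a manifold, horseshoes and periodic points survive perturbation, and one has to determine exactly what they force. In the $C^1$-topology, neither generic $\Omega$-stability nor a countable generic classification is possible \cite{AS,Si}.

The proof is organized around a class of morphisms $\varphi\colon\Sigma'\to\Sigma$ between SFTs, which we call \emph{covers}. They are defined by two conditions on finite automata and one condition on integer matrices, with no reference to a manifold. There are three main steps.
\begin{itemize}
\item[(1)] Given a morphism $CR(f)\to\Sigma$ and a cover $\varphi$, a small perturbation of $f$ makes the morphism lift through $\varphi$. For this, we build from $\varphi$ a skew product whose fiber is a contractible $3$-complex, and insert it into a hyperbolic set.
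\item[(2)] Conversely, after two topological horseshoes over $\Sigma$ have been created, no further small perturbation can make the morphism lift through anything but a cover.
\item[(3)] Since the same class appears in (1) and (2), a back-and-forth argument gives the conjugacy.
\end{itemize}
The last step is of the kind used in projective Fra\"iss\'e theory \cite{IS,KR}; for related limits of subshifts, see \cite{Do,DMT,Hor}. The number $29$ comes from the room needed in step (1), and we have not tried to minimize it. We do not know whether the theorems hold in lower dimensions.

The rest of the paper has six sections. Section 2 fixes the terminology and states the results we quote. Covers are introduced in Section 3. In Section 4, we deduce Theorems \ref{main} and \ref{stable} from Lemma \ref{generic}. Section 5 constructs two skew products, which are used in Section 6 to prove that lemma. In Section 7, we show that the periodic orbits of a generic map are chain components, and we determine the SFT factors of its chain recurrent set.

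\section{Preliminaries}

\subsection{{\it Systems and chain recurrence}}

A \emph{system} is a compact metric space $X$, possibly empty, with a map $T\colon X\to X$ that is continuous if $\cF=\cC$ and a homeomorphism if $\cF=\cH$. Put $\T=\{0,1,2,\dots\}$ in the first case and $\T=\Z$ in the second. A set $A$ is \emph{invariant} if $T^n(A)\subset A$ for all $n\in\T$. A \emph{morphism} is a continuous equivariant map, not necessarily surjective. We write $\cP(X)=\cP(T)$.

A point $x$ is \emph{chain recurrent} if for each $\delta>0$ there are points $x=x_0,x_1,\dots,x_k=x$, $k\ge1$, with $d(Tx_i,x_{i+1})\le\delta$. These points form the closed set $CR(X)=CR(T)$, and $X$ is called chain recurrent if $X=CR(X)$. We use the following standard facts; see \cite{A} and \cite[Lemma 3.1]{Ka}.
\begin{itemize}
\item[(R1)] $T$ maps $CR(X)$ onto itself, and $CR(X)$ is a chain recurrent system. Morphisms preserve chain recurrence of points.
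\item[(R2)] Every neighborhood of $CR(f)$ contains $CR(g)$ for all $g$ close to $f$. For closed invariant sets $X_1\supset X_2\supset\cdots$, we have $CR(\bigcap_nX_n)=\bigcap_nCR(X_n)$.
\item[(R3)] If $X$ is chain recurrent and $T(O)\subset A\subset O$ with $O$ open and $A$ closed, then $O=A$, and both $A$ and $X\setminus A$ are invariant.
\end{itemize}

\subsection{{\it Subshifts of finite type and lifts}}

The \emph{vertex shift} of a finite directed graph is the space of its paths $(x_n)_{n\in\T}$ with the shift map $\sigma$. An SFT is a system conjugate to a vertex shift. The chain recurrent set of an SFT has dense periodic points and is a finite disjoint union of irreducible SFTs. If $\Sigma$ is irreducible with period $q$, then $\cP(\Sigma)$ consists of multiples of $q$ and contains all the large ones. Moreover, $\Sigma$ splits into $q$ cyclically permuted clopen sets, on each of which $\sigma^q$ is a mixing SFT \cite{LM}. We need a special case of Boyle's extension lemma \cite{Boy}, \cite[Section 10.3]{LM}.
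\begin{itemize}
\item[(B)] If $X$ is a two-sided subshift, $Y$ is a two-sided mixing SFT, and $\cP(X)\subset\cP(Y)$, then there is a morphism $X\to Y$.
\end{itemize}

\emph{From now on, the letters $\Sigma,B,W,Z$, with or without decorations, denote chain recurrent SFTs.} Given morphisms $\Sigma_1\to\Sigma\leftarrow\Sigma_2$, their fiber product is an SFT, and $\Sigma_1\times_\Sigma\Sigma_2$ denotes its \emph{chain recurrent set}.

A morphism $\pi\colon X\to\Sigma$ \emph{lifts} through a morphism $\varphi\colon\Sigma'\to\Sigma$ if there is a morphism $\tilde\pi\colon CR(X)\to\Sigma'$ with $\varphi\tilde\pi=\pi$ on $CR(X)$. When $\pi$ and $\varphi$ are understood, we say that $X$ lifts. In that case, every system that maps to $X$ over $\Sigma$ lifts too.

\begin{lem}\label{persist}
Let $X_1\supset X_2\supset\cdots$ be closed invariant subsets of a system, and let $\pi\colon X_1\to\Sigma$ be a morphism. If $X=\bigcap_nX_n$ lifts through $\varphi$, then so does some $X_n$.
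\end{lem}

\begin{proof}
We may assume that $\Sigma$ and $\Sigma'$ are vertex shifts. Then $\varphi$ is given by a local rule on a finite interval $J\subset\T$ containing $0$ and $1$. Extend $z\mapsto\tilde\pi(z)_0$ to a locally constant function $\ell$ on an open neighborhood of $CR(X)$. Consider the points $z$ for which the word $(\ell(T^kz))_{k\in J}$ is defined, occurs in $\Sigma'$, and is sent to $\pi(z)_0$ by the local rule. They form an open set containing $CR(X)$. By (R2), it contains some $CR(X_n)$, on which $z\mapsto(\ell(T^kz))_{k\in\T}$ is a lift.
\end{proof}

\subsection{{\it Codings}}

Fix a countable base of $M$ that is closed under finite unions. A \emph{coding} $c$ consists of a vertex shift $\Sigma$, called its \emph{target}, and pairwise disjoint members $V_a$ of the base, indexed by the vertices. Its \emph{mesh} is the largest diameter of the $V_a$. Let
\[
\cU_c=\Big\{g\in\cF(M)\colon CR(g)\subset\bigcup_{a\to a'}\big(V_a\cap g^{-1}(V_{a'})\big)\Big\}.
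\]
This set is open by (R2). For $g\in\cU_c$, itineraries define a morphism $\pi_c^g\colon CR(g)\to\Sigma$. There are countably many codings and countably many morphisms between vertex shifts.

\begin{lem}\label{coding}
The following statements hold.
\begin{itemize}
\item[(1)] Every morphism $\pi$ from $CR(f)$ to a vertex shift $\Sigma$ equals $\pi_c^f$ for some $c$. The sets $V_a$ can be taken in given neighborhoods of the sets $\{z\colon\pi(z)_0=a\}$.
\item[(2)] If $\varphi\pi_{c'}^f=\pi_c^f$, then $\varphi\pi_{c'}^g=\pi_c^g$ for all $g$ close to $f$.
\item[(3)] For $f\in\cU_c$ there is $\epsilon>0$ such that if $g\in\cU_c$ and the morphisms $p\colon X\to CR(f)$, $\iota\colon X\to CR(g)$ are uniformly $\epsilon$-close, then $\pi_c^g\iota=\pi_c^fp$.
\end{itemize}
\end{lem}

\begin{proof}
The sets $\{z\in CR(f)\colon\pi(z)_0=a\}$ are compact and disjoint, which gives (1) and (3). For (2), consider the pairs $(g,z)$ such that the local rule of $\varphi$, applied to the $c'$-itinerary of $z$ under $g$, is defined and returns the $c$-symbol of $z$. They form an open set containing $\{f\}\times CR(f)$, so (R2) applies.
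\end{proof}

\subsection{{\it Results from topology}}

We quote the following results, where $m=\dim M$.
\begin{itemize}
\item[(T1)] The maps $f$ with $\dim CR(f)=0$ are dense in $\cF(M)$ \cite{AHK,KOU}.
\item[(T2)] For $m\ge7$, every topological embedding $\R^m\to\R^m$ is a limit of diffeomorphisms, uniformly on compact sets. This combines the generalized Schoenflies theorem \cite{Br}, the stable homeomorphism theorem \cite{Ki}, and Connell's approximation theorem \cite{Co}.
\item[(T3)] Let $C\subset O\subset M$ with $C$ compact and $O$ open. An embedding $O\to M$ sufficiently close to the inclusion in the compact-open topology agrees on $C$ with a homeomorphism of $M$ that is supported in $O$ and is as close to the identity as we wish \cite{EK}.
\item[(T4)] Two orientation-preserving smooth embeddings of a closed $k$-ball into an open $k$-ball differ by a compactly supported diffeomorphism of the open ball \cite{Pa}.
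\item[(T5)] A finite contractible CW complex of dimension at most $3$ is homeomorphic to a retract of $\R^7$. Indeed, it embeds by the Menger--N\"obeling theorem, and it is an absolute retract \cite{Bor}.
\end{itemize}

\section{Preparatory lemmas on covers}

A \emph{family} over $\Sigma$ will always mean a collection of maps depending on $x\in\Sigma$ in a locally constant way. A \emph{module} over $\Sigma$ is a free abelian group $A$ of finite rank with a family of endomorphisms $A_x$. A homomorphism of modules is a group homomorphism, independent of $x$, that intertwines the two families. We can form direct sums, tensor products, and duals, the dual $A^*$ carrying the transposed endomorphisms. Let $\one$ be the group $\Z$ with the identity endomorphisms.

A basis of $A$, indexed by $I$, determines the SFT
\[
S(A)=\{(x,i)\in\Sigma\times I^{\T}\colon\text{the $(i_{n+1},i_n)$ entry of $A_{\sigma^nx}$ is non-zero for all $n\in\T$}\}.
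\]
Fix a morphism $\varphi\colon\Sigma'\to\Sigma$. We call the basis \emph{good} if the projection $S(A)\to\Sigma$ lifts through $\varphi$, and we call $A$ good if it has a good basis. Two properties will be used repeatedly.
\begin{itemize}
\item[(M1)] If $A$ is good, then $A\otimes N$ is good for every module $N$.
\item[(M2)] If $0\to A'\to A\to A''\to0$ is exact and $A'$, $A''$ are good, then $A$ is good.
\end{itemize}
For (M1), a product basis gives a morphism $S(A\otimes N)\to S(A)$ over $\Sigma$. For (M2), complete a good basis of $A'$ by preimages of a good basis of $A''$. The matrices are then block triangular, so $CR(S(A))\subset S(A')\sqcup S(A'')$ by (R3).

A family $P$ of self-maps of a non-empty finite set $I$ gives a module $\Z[P]$ with basis $I$. With this basis and its dual, which we call standard,
\begin{align*}
S(\Z[P])&=\{(x,i)\colon i_{n+1}=P_{\sigma^nx}(i_n)\text{ for all }n\},\\
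S(\Z[P]^*)&=\{(x,i)\colon i_n=P_{\sigma^nx}(i_{n+1})\text{ for all }n\}.
\end{align*}

\begin{defi}
The morphism $\varphi\colon\Sigma'\to\Sigma$ is a \emph{cover} if
\begin{itemize}
\item[(C1)] the standard basis of $\Z[P]$ is good for some $P$,
\item[(C2)] the standard basis of $\Z[P']^*$ is good for some $P'$,
\item[(C3)] there is a good module $Y$ such that $\one\oplus Y$ is good.
\end{itemize}
\end{defi}

The first lemma is a homological criterion for (C3). Its proof uses a cofinality argument familiar from $K$-theory; compare \cite{T}.

\begin{lem}\label{euler}
Assume {\rm(C1)} and {\rm(C2)}. If some bounded chain complex of good modules has homology $\one$ in one degree and $0$ in the others, then $\varphi$ is a cover.
\end{lem}

\begin{proof}
Summing coordinates gives a surjection $\Z[P]\to\one$; let $N'$ be its kernel. Dually, there is an injection $\one\to\Z[P']^*$ with free cokernel $N''$. Write $\Z[P]=N'\oplus\Z$ and $\Z[P']^*=\Z\oplus N''$ as groups. Their endomorphisms take the form of the first two of the matrices
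\[
\begin{pmatrix}a_x&b_x\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&c_x\\0&d_x\end{pmatrix},\qquad
\begin{pmatrix}a_x&b_x&0\\0&1&c_x\\0&0&d_x\end{pmatrix}.
\]
The third matrix defines a module $E$ on the group $N'\oplus\Z\oplus N''$. The homomorphisms $(n',k)\mapsto(n',k,0;k)$ and $(n',k,n'';l)\mapsto(k-l,n'')$ form an exact sequence
\[
0\to\Z[P]\to E\oplus\one\to\Z[P']^*\to0.
\]
So $E\oplus\one$ is good by (M2). By (M1), for every module $N$, the module $\bar N=E\otimes N$ has the property that $N\oplus\bar N$ is good.

Call two modules equivalent if they become isomorphic after a good module is added to each. By the above, the classes $[N]$ form a group under direct sum. If $0\to N_1\to N_2\to N_3\to0$ is exact, then $N_2\oplus\bar N_1\oplus\bar N_3$ is good by (M2), and so $[N_2]=[N_1]+[N_3]$. Applying this to the cycles and boundaries of the given complex $(C_k)$, we get $\pm[\one]=\sum_k(-1)^k[C_k]=0$. This is (C3).
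\end{proof}

\begin{lem}\label{basic}
Covers have the following properties.
\begin{itemize}
\item[(1)] The identity is a cover. If $\varphi\varphi'$ is a cover, then so is $\varphi$.
\item[(2)] If $\Sigma'\to\Sigma$ is a cover and $\psi\colon B\to\Sigma$ is any morphism, then the projection $B\times_\Sigma\Sigma'\to B$ is a cover.
\item[(3)] Under a cover, every fixed point of $\sigma^n$ has a preimage fixed by $\sigma^n$. In particular, covers are surjective.
\end{itemize}
\end{lem}

\begin{proof}
(1) is immediate. For (2), a module $A$ over $\Sigma$ pulls back to the module $(A_{\psi(b)})$ over $B$, and good bases remain good. For (3), let $\sigma^nx=x$ and take $Y$ as in (C3). The traces of $A_{\sigma^{n-1}x}\cdots A_x$ for $A=Y$ and $A=\one\oplus Y$ differ by $1$, so one of them is non-zero. Expanding it in a good basis, we find a fixed point of $\sigma^n$ in $S(A)$ over $x$. Its image in $\Sigma'$ is the required point.
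\end{proof}

The next lemma is a variant of Boyle's blowing-up construction \cite{Boy}. Let $\Sigma_{\le L}$ be the finite set of periodic points of $\Sigma$ with period at most $L$.

\begin{lem}\label{blow}
For any $\Sigma$ and $L\ge1$, there is a morphism $\Sigma^\circ\to\Sigma$ such that $\Sigma^\circ$ has no point of period at most $L$, and $\Sigma^\circ\sqcup\Sigma_{\le L}\to\Sigma$ is a cover.
\end{lem}

\begin{proof}
By expansiveness, $\Sigma_{\le L}$ has a clopen neighborhood $C$ that contains no other entire orbit. On $I=\Z/(L+1)\Z$, put $P'_x(i)=i+1$ for all $x$. Put $P_x(i)=i+1$ for $x\in C$, and $P_x(i)=0$ for $x\notin C$. Let
\[
\Sigma^\circ=CR(S(\Z[P]))\sqcup CR(S(\Z[P']^*)).
\]
Over a point of $\Sigma_{\le L}$, the $I$-coordinate has period $L+1$, so $\Sigma^\circ$ has no point of period at most $L$. Conditions (C1) and (C2) hold by construction. The kernel $N$ of $\Z[P]\to\one$ satisfies $N_x=0$ for $x\notin C$. Hence $S(N)$ projects into $\Sigma_{\le L}$, and $N$ is good. Now apply Lemma \ref{euler} to the complex $N\to\Z[P]$.
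\end{proof}

\begin{lem}\label{periods}
If $\cP(\Sigma)\subset\cP(\Sigma')$, then the projection $\Sigma\times\Sigma'\to\Sigma$ is a cover.
\end{lem}

\begin{proof}
Take $L$ so large that for each irreducible component $Z$ of $\Sigma'$, every multiple of its period that exceeds $L$ lies in $\cP(Z)$. By Lemmas \ref{basic}(1) and \ref{blow}, it suffices to find a morphism $\Sigma^\circ\sqcup\Sigma_{\le L}\to\Sigma'$. On $\Sigma_{\le L}$, one exists by hypothesis.

Let $X$ be the part of $\Sigma^\circ$ over an irreducible component of $\Sigma$ with period $q$. We have $q\ell\in\cP(\Sigma')$ for all large primes $\ell$. Two of these numbers lie in $\cP(Z)$ for the same component $Z$ of $\Sigma'$, so the period $q'$ of $Z$ divides $q$. Thus both $X$ and $Z$ split into $q'$ cyclically permuted clopen sets. Choose one of each, say $X_0$ and $Z_0$. If $\sigma^{q'k}$ has a fixed point in $X_0$, then $q'k>L$, so it has a fixed point in $Z_0$. By (B), there is a morphism $(X_0,\sigma^{q'})\to(Z_0,\sigma^{q'})$, and it extends uniquely to a morphism $X\to Z$. If $\cF=\cC$, we apply this argument to the corresponding two-sided shifts, and compose with a power of $\sigma$ to remove the dependence on negative coordinates.
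\end{proof}

\section{Reduction of Theorems \ref{main} and \ref{stable} to Lemma \ref{generic}}

\begin{defi}
Let $K$ be a chain recurrent system. A morphism $\pi\colon K\to\Sigma$ is \emph{essential} if every $\varphi\colon\Sigma'\to\Sigma$ through which it lifts is a cover. The system $K$ is \emph{saturated} if it has the following properties.
\begin{itemize}
\item[(S1)] Every morphism $K\to\Sigma$ lifts through every cover of $\Sigma$.
\item[(S2)] For any morphisms $\pi\colon K\to\Sigma$, $\varphi\colon\Sigma'\to\Sigma$ and any $\epsilon>0$, there are
\begin{itemize}
\item[$\bullet$] morphisms $\beta\colon K\to B$ and $\psi\colon B\to\Sigma$ such that $\pi=\psi\beta$ and the fibers of $\beta$ have diameter less than $\epsilon$,
\item[$\bullet$] a clopen invariant set $U\subset K$ and an essential morphism $\rho\colon U\to B\times_\Sigma\Sigma'$ whose first component is $\beta|_U$.
\end{itemize}
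\end{itemize}
\end{defi}

If $\varphi=\id$ in (S2), then $\beta|_U$ is essential, and hence so is $\beta$. Thus every morphism from a saturated system to $\Sigma$ factors through essential morphisms with arbitrarily small fibers. In particular, saturated systems are zero-dimensional. The following lemma is proved in Section 6.

\begin{lem}\label{generic}
If $\dim M\ge29$, then there is a residual set $\cR(M)\subset\cF(M)$ such that for every $f\in\cR(M)$,
\begin{itemize}
\item[(1)] $f|_{CR(f)}$ is saturated,
\item[(2)] for each $\epsilon>0$, there is a coding $c$ of mesh less than $\epsilon$ such that $f\in\cU_c$ and $\pi_c^g$ is essential for all $g$ in a neighborhood of $f$.
\end{itemize}
\end{lem}

To use it, we need three facts about essential morphisms.

\begin{lem}\label{onto}
If $K$ is zero-dimensional and $\pi\colon K\to\Sigma$ is essential, then $\pi$ is surjective and $\cP(K)=\cP(\Sigma)$.
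\end{lem}

\begin{proof}
Let $\Sigma$ be a vertex shift, and let $\sigma^nx=x$. Take a clopen partition of $K$ on whose members $\pi(\cdot)_0$ is constant, and draw an edge $C\to C'$ when $T(C)$ meets $C'$. Then $\pi$ factors through the chain recurrent set $\Sigma'$ of the resulting vertex shift, so $\Sigma'\to\Sigma$ is a cover. By Lemma \ref{basic}(3), there is a closed path of length $n$ over $x$. Letting the mesh of the partition tend to $0$, we get a fixed point of $T^n$ in $\pi^{-1}(x)$. Both assertions follow.
\end{proof}

\begin{lem}\label{transfer}
Let $K$ be saturated, let $\pi\colon K\to\Sigma$ be essential, and let $\varphi\colon Z\to\Sigma$ be a cover. Then $\pi$ has a surjective lift $\tilde\pi\colon K\to Z$ with the following property. If $\varphi'\colon Z\to\Sigma'$ is a cover, and some saturated system has an essential morphism to $\Sigma'$, then $\varphi'\tilde\pi$ is essential.
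\end{lem}

\begin{proof}
Apply (S2) to $\pi$ and $\varphi$, and put $W=B\times_\Sigma Z$. Since $\pi$ is essential, $\psi$ is a cover. By Lemma \ref{basic}(2), so is the projection $\kappa\colon W\to Z$. Define $\tilde\pi=\kappa\rho$ on $U$, and use on $K\setminus U$ any lift given by (S1). Then $\varphi\tilde\pi=\pi$, and $\tilde\pi$ is surjective because $\rho$ and $\kappa$ are.

Let $K'$ be saturated and let $\pi'\colon K'\to\Sigma'$ be essential. Suppose that $\varphi'\tilde\pi$ lifts through $\chi\colon\Sigma''\to\Sigma'$. Then $\rho$ lifts through the projection $W\times_{\Sigma'}\Sigma''\to W$, which is therefore a cover. By (S1) for $K'$, the morphism $\pi'$ lifts successively through the three covers
\[
W\times_{\Sigma'}\Sigma''\longrightarrow W\longrightarrow Z\longrightarrow\Sigma'.
\]
Their composition factors through $\chi$. So $\pi'$ lifts through $\chi$, and $\chi$ is a cover.
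\end{proof}

\begin{lem}\label{back}
Let $K$, $K'$ be saturated, and let $\pi\colon K\to\Sigma$, $\pi'\colon K'\to\Sigma$ be essential. Then there is a conjugacy $h\colon K\to K'$ with $\pi'h=\pi$.
\end{lem}

\begin{proof}
Starting from $\pi_0=\pi$ and $\pi'_0=\pi'$, we construct essential morphisms $\pi_n\colon K\to\Sigma_n$ and $\pi'_n\colon K'\to\Sigma_n$. For even $n$, use (S2) to write $\pi_n=\psi_n\pi_{n+1}$, where $\pi_{n+1}\colon K\to\Sigma_{n+1}$ is essential and has fibers of diameter less than $1/(n+1)$. Then $\psi_n$ is a cover. Lemma \ref{transfer}, applied to $\pi'_n$ with $\varphi=\psi_n$ and $\varphi'=\id$, gives an essential $\pi'_{n+1}$ with $\pi'_n=\psi_n\pi'_{n+1}$. For odd $n$, exchange the roles of $K$ and $K'$.

We obtain morphisms from $K$ and $K'$ to the inverse limit of $(\Sigma_n,\psi_n)$. They are injective because the fibers shrink, and surjective by Lemma \ref{onto} and compactness. Composing one with the inverse of the other gives $h$.
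\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The condition is clearly necessary. Suppose that $\cP(f)=\cP(g)$. The systems $CR(f)$ and $CR(g)$ are saturated, so they have essential morphisms to some $\Sigma$ and $\Sigma'$, respectively. By Lemma \ref{onto}, $\cP(\Sigma)=\cP(\Sigma')$. By Lemma \ref{periods}, both projections of $Z=\Sigma\times\Sigma'$ are covers. Lemma \ref{transfer} now gives an essential morphism $CR(f)\to\Sigma'$, and Lemma \ref{back} gives the conjugacy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Take $c$ as in Lemma \ref{generic}(2). For $g\in\cR(M)$ close to $f$, Lemma \ref{back} gives a conjugacy $h$ with $\pi_c^gh=\pi_c^f$. Then $x$ and $h(x)$ lie in the same set $V_a$.
\end{proof}

\section{Two skew products}

Let $\mu>0$, $\mu\ne1$. A \emph{$\mu$-family} over $\Sigma$ is a family $G$ of continuous self-maps of $\R^{14}$, required to be homeomorphisms if $\cF=\cH$, such that $G_x(v)=\mu v$ for large $|v|$. The skew product $(x,v)\mapsto(\sigma x,G_x(v))$ extends to $\Sigma\times(\R^{14}\cup\{\infty\})$. By (R3), $\Sigma\times\{\infty\}$ is clopen in its chain recurrent set. We denote the rest of that set by $K(G)$. It is the largest compact chain recurrent subsystem of $\Sigma\times\R^{14}$.

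The next lemma realizes covers by such skew products. The way the complex is built is inspired by Oliver's construction of group actions on contractible complexes \cite{O}.

\begin{lem}\label{model}
For every cover $\varphi\colon\Sigma'\to\Sigma$, there is a $\mu$-family $G$ over $\Sigma$ such that $K(G)$ lifts through $\varphi$.
\end{lem}

\begin{proof}
For a family $F$ of continuous self-maps of a compact metric space $X$, a \emph{trajectory} is a pair $(x,p)\in\Sigma\times X^{\T}$ such that for all $n$,
\[
p_{n+1}=F_{\sigma^nx}(p_n)\quad\text{if }\mu<1,\qquad\quad p_n=F_{\sigma^nx}(p_{n+1})\quad\text{if }\mu>1.
\]
Call $F$ \emph{liftable} if the system of its trajectories lifts through $\varphi$. Call a basis of a module \emph{admissible} if it is good (when $\mu<1$), or if its dual basis is good (when $\mu>1$). By (C1) or (C2), there is a liftable family $P$ on a non-empty finite set $I$. By (C3) and (M1), for every module $N$ there is a module $Y$ such that $Y$ and $N\oplus Y$ have admissible bases. All choices below are made constant on the members of a finite clopen partition of $\Sigma$.

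{\bf Step 1.} We construct a finite contractible complex $X$ of dimension at most $3$, subcomplexes $\emptyset=X_{-1}\subset X_0\subset\cdots\subset X_4=X$, and a family $F$ preserving each $X_j$. The complex $X_j$ will be obtained by attaching cells to $X_{j-1}$, and these cells will index an admissible basis of a module $A^j$ such that
\begin{equation}\label{carrier}
F_x(\text{cell }i)\subset X_{j-1}\cup\bigcup\{\text{cell }l\colon(A^j_x)_{li}\ne0\}.
\end{equation}

Let $X_2$ be the join $I*I*I$, a simply connected $2$-complex, and let $X_0$, $X_1$ be its skeleta. On $X_2$, let $F_x=P_x*P_x*P_x$. This map sends $j$-simplices onto $j$-simplices, so it induces a family $P^j$ on the set of $j$-simplices. Put $A^j=\Z[P^j]$ for $j\le2$. The standard basis is admissible, since taking first vertices turns a trajectory of $P^j$ into a trajectory of $P$.

Choose $Y$ as above for the module $N=H_2(X_2)$, and put $A^3=Y$. Form $X_3$ by attaching, at a vertex of $X_2$, one $2$-sphere $S_i$ for each element of an admissible basis of $Y$. The union of $X_2$ and the spheres $S_l$ with $(Y_x)_{li}\ne0$ is simply connected. By the Hurewicz theorem, $F_x$ extends over $S_i$ as a map into this union representing $\sum_l(Y_x)_{li}[S_l]$. Then $H_2(X_3)=N\oplus Y$ as a module.

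Put $A^4=N\oplus Y$, and form $X_4$ by attaching $3$-cells along maps that represent an admissible basis of $A^4$. This complex is simply connected and acyclic, hence contractible. The composition of the $i$-th attaching map with $F_x$ is null-homologous in the simply connected subcomplex on the right of \eqref{carrier}. It is therefore null-homotopic there, and $F_x$ extends over the $i$-th cell as required.

{\bf Step 2.} We show by induction that $F|_{X_j}$ is homotopic in $X_j$ to a liftable family $F^j$. Take $F^0=F|_{X_0}$. Given $F^{j-1}$, let $H_{x,t}$ be a homotopy in $X_{j-1}$ from $F_x$ to $F^{j-1}_x$. Set $F^j=F^{j-1}$ on $X_{j-1}$. On a new cell with characteristic map $\chi$, set
\[
F^j_x(\chi(v))=
\begin{cases}
F_x(\chi(2v))&\text{if }|v|\le1/2,\\
H_{x,2|v|-1}(\chi(v/|v|))&\text{if }1/2\le|v|\le1.
\end{cases}
\]
This map is homotopic to $F_x|_{X_j}$. Let $C$ be the union of the cores $\chi(\{|v|\le1/2\})$ of the new cells. It is compact and disjoint from $X_{j-1}$, and $F^j_x(X_j\setminus C)\subset X_{j-1}$.

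Consider the chain recurrent trajectories of $F^j$. If $\mu<1$, the shift maps $\{p_0\notin C\}$ into $\{p_0\in X_{j-1}\}$. If $\mu>1$, it maps $\{p_0\notin X_{j-1}\}$ into $\{p_0\in C\}$. In both cases, (R3) splits these trajectories into two clopen invariant sets: those lying in $X_{j-1}$ and those lying in $C$. The first set lifts by induction. By \eqref{carrier}, recording the cells visited maps the second set to $S(A^j)$ if $\mu<1$, and to $S((A^j)^*)$ if $\mu>1$. So it lifts as well.

{\bf Step 3.} We thicken $F^4$ to a family of H\'enon type. By (T5), we may assume that $X$ lies in the ball of radius $1/2$ in $\R^7$ and that $r\colon\R^7\to X$ is a retraction. For small $\delta>0$, choose smooth maps $\Phi_x\colon\R^7\to\R^7$ that are $\delta$-close to $F^4_x\circ r$ on the unit ball, and put
\[
J_x(p,q)=(\Phi_x(p)+\delta q,\,-\delta p),\qquad(p,q)\in\R^7\times\R^7.
\]
This is an orientation-preserving diffeomorphism, and it sends the closed unit ball $D\subset\R^{14}$ into its interior. Let $\nu=\min\{\mu,\mu^{-1}\}$. By (T4), there is a diffeomorphism $h_x$ supported in $\Int D$ such that $\hat J_x(v)=h_x(\nu v)$ agrees with $J_x$ on $D$. Let $G_x=\hat J_x$ if $\mu<1$, and $G_x=\hat J_x^{-1}$ if $\mu>1$. Then $G$ is a $\mu$-family.

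Every point of $K(G)$ lies on a bounded bi-infinite orbit. Since $|\hat J_x(v)|\le\max\{1,\nu|v|\}$, the fiber coordinates $(p_n,q_n)$ of this orbit lie in $D$. Hence $p_{n+1}$ is $2\delta$-close to $F^4_{\sigma^nx}(r(p_n))$ if $\mu<1$, and $p_n$ is $2\delta$-close to $F^4_{\sigma^nx}(r(p_{n+1}))$ if $\mu>1$. So $(x,(r(p_n))_{n\in\T})$ satisfies the equations of a trajectory of $F^4$ up to an error that tends to $0$ with $\delta$. By Lemma \ref{persist}, the system of all approximate trajectories with small enough error lifts. Therefore $K(G)$ lifts when $\delta$ is small.
\end{proof}

The second skew product creates an isolated copy of a prescribed SFT.

\begin{lem}\label{insert}
For every morphism $\omega\colon W\to\Sigma$, there is a $\mu$-family $G$ over $\Sigma$ such that $K(G)$ is conjugate over $\Sigma$ to $\Sigma\sqcup W$.
\end{lem}

\begin{proof}
Let $\Sigma$ be a vertex shift. Realize $W$ as a subsystem of a map $R_0\in\cF(S^{13})$ that is joined to the identity by a path in $\cF(S^{13})$. For $\cF=\cH$, use a Smale horseshoe with enough branches. For $\cF=\cC$, embed $W$ in a disc and use the Tietze theorem. Extend $R_0$ to a path $(R_t)_{t\in\R}$ with $R_t=\id$ for $|t|\ge1$. Fix $0<c<1/|\log\mu|$, and put $W_x=\{w\in W\colon\omega(w)_0=x_0\}$. For $z\in S^{13}$ and $t\in\R$, define
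\[
G_x(e^tz)=e^{t'}R_{t'}(z),\qquad t'=t+\min\{1,\,c|t|+c\dist(z,W_x)\}\log\mu,
\]
where $\dist(z,\emptyset)=\infty$. Let $G_x(0)=0$. Then $G_x(v)=\mu v$ near $0$ and near $\infty$. For fixed $z$, the map $t\mapsto t'$ is an increasing homeomorphism. Hence $G$ is a $\mu$-family.

The coordinate $t$ is monotone along orbits, and $t'\ne t$ when $t\ne0$. By (R3), every point of $K(G)$ has $v=0$ or $t=0$. An orbit $(\sigma^nx,z_n)$ stays in $\{t=0\}$ exactly when $z_n\in W_{\sigma^nx}$ for all $n\in\T$, that is, when $z_0\in W$ and $\omega(z_0)=x$. Thus $K(G)=(\Sigma\times\{0\})\sqcup\{(\omega(w),w)\colon w\in W\}$.
\end{proof}

\section{Proof of Lemma \ref{generic}}

In this section, $m=\dim M\ge29$. We call $f\in\cF(M)$ \emph{flexible} if $B=CR(f)$ is an SFT and there are $\lambda>1$ and a clopen invariant partition $B=B_1\sqcup B_2$ with the following property. For any $\lambda^{-1}$-family $G^1$ over $B_1$, any $\lambda$-family $G^2$ over $B_2$, and any $\epsilon>0$, there are $g\in\cF(M)$ that is $\epsilon$-close to $f$ and a conjugacy
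\[
\iota\colon K(G^1)\sqcup K(G^2)\to CR(g)\quad\text{with}\quad d(\iota(b,v),b)<\epsilon\text{ for all }(b,v).
\]
The proof of the next lemma is a local, affine version of the fitting method of Smale and Shub--Sullivan \cite{SS}.

\begin{lem}\label{flexible}
Flexible maps are dense in $\cF(M)$.
\end{lem}

\begin{proof}
{\bf Step 1: smoothing.} Let $\cU\subset\cF(M)$ be non-empty and open. By (T1), take $f_0\in\cU$ with $\dim CR(f_0)=0$. Cover $CR(f_0)$ by finitely many disjoint open sets, each contained in a coordinate ball that $f_0$ maps into a coordinate ball. Identify their union $V$ smoothly with an open subset of $\R^m$. Choose a compact neighborhood $V_0$ of $CR(f_0)$ and a compact set $V_1\subset V$ with $V_0\cup f_0(V_0)\subset\Int V_1$. Shrinking $\cU$, we may assume that $CR(g)\subset V_0$ and $g(V_0)\subset\Int V_1$ for all $g\in\cU$.

There is $f_1\in\cU$ that is smooth near $V_0$, and is a local diffeomorphism there if $\cF=\cH$. This is clear for $\cF=\cC$. For $\cF=\cH$, use (T2) to approximate $f_0$ by a smooth embedding $e$ on each of the disjoint open sets, apply (T3) to $f_0^{-1}e$, and precompose $f_0$ with the resulting homeomorphisms.

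{\bf Step 2: a flow.} For small $\eta>0$, take a smooth $2\eta$-periodic vector field on $\R$ with zero set $\eta\Z$ that is linear near each zero, with slope $-1$ at the even multiples of $\eta$ and slope $1$ at the odd ones. Take its $m$-fold product, and multiply by a cut-off function supported in $V$ and equal to $1$ on a fixed neighborhood of $V_1$. The resulting flow $\Psi_t$ on $M$ moves points by $O(\eta)$, uniformly in $t$. All changes in Steps 3 and 4 have size $O(\eta)$, so we stay in $\cU$ if $\eta$ is small.

Let $p\in\eta\Z^m$ be near $V_1$ and have $j$ odd coordinates. On the cube $O_p=p+(-\eta,\eta)^m$, there are smooth coordinates $(x,y)\in\R^j\times\R^{m-j}$ with $\Psi_t(x,y)=(e^tx,e^{-t}y)$. Put $W^u(p)=\{y=0\}$ and $W^s(p)=\{x=0\}$. For $\xi\in\R^m$, let $u(\xi)$ be the number of its coordinates outside $2\eta\Z$, and let $u^*(\xi)$ be the number of its coordinates in $\eta+2\eta\Z$. Thus $u(\xi)$ is the dimension of the unstable manifold through $\xi$, and $u^*(\xi)$ is the codimension of the stable one. The sets $S_j=\{u\le j\}$ are closed, the sets $\{u^*\le j\}$ are open, and
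\begin{equation}\label{attract}
\dist(\Psi_t(\xi),S_j)\to0\quad(t\to\infty),\quad\text{uniformly on compact subsets of }V_1\cap\{u^*\le j\}.
\end{equation}

{\bf Step 3: general position.} By Sard's theorem, after composing $f_1$ with a small translation near $V_1$, we may assume that each $f_1|_{W^u(p)}$ is transverse to each $W^s(q)$ at the points of $V_0$. Then
\begin{equation}\label{general}
u^*(f_1(\xi))\le u(\xi)\quad\text{for all }\xi\in V_0.
\end{equation}
The points where both sides equal $j$ form the compact set $V_0\cap S_j\cap f_1^{-1}\{u^*\ge j\}$, and they are isolated in it by transversality. So the set $E$ where equality holds is finite.

For $a\in E$, define $p(a)$ and $q(a)$ by $a\in W^u(p(a))$ and $f_1(a)\in W^s(q(a))$. In the corresponding coordinates, write $a=(a,0)$ and $f_1(a)=(0,\bar a)$. By linear changes of $x$ and of $y$ in each $O_p$, we arrange that distinct points of $E\cap W^u(p)$ have distinct first $x$-coordinates, and distinct points of $f_1(E)\cap W^s(p)$ have distinct first $y$-coordinates.

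We now modify $f_1$ so that, for small $(x,y)$,
\begin{equation}\label{affine}
f_1(a+x,y)=(L_ax,\ \bar a+L'_ay),
\end{equation}
where $L_a$ and $L'_a$ have the form $\operatorname{diag}(\pm1,1,\dots,1)$. A change made near $a$ with values in $O_{q(a)}$ preserves \eqref{general} and $E$, provided that the $x$-component of $f_1(a+x,0)$ still vanishes only at $x=0$. By transversality, the upper left block of $Df_1(a)$ is invertible. A $C^1$-small change makes $f_1$ affine near $a$, with an invertible linear part $D_1$. By block triangular factorization, $D_1$ is joined to some $D_0=L_a\oplus L'_a$ by a smooth path $D_t$ of invertible matrices with invertible upper left block. Replace $\zeta\mapsto D_1\zeta$ by $\zeta\mapsto D_{\tau(|\zeta|)}\zeta$, where $\tau=0$ near $0$, $\tau=1$ outside a small interval, and $\sup_s|s\tau'(s)|$ is small. This is still a diffeomorphism, and it gives \eqref{affine}. If $\cF=\cC$, we finally multiply the term $\bar a$ by a cut-off function vanishing near $a$. So in that case we may assume $\bar a=0$.

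{\bf Step 4: the chain recurrent set.} Let $f=\Psi_t\circ f_1$ and $\lambda=e^t$, with $t$ large. For $a,a'\in E$, write $a\to a'$ if $q(a)=p(a')$. Fix disjoint open boxes $N_a\ni a$, independent of $t$, on which \eqref{affine} holds. We claim that for large $t$,
\begin{equation}\label{boxes}
CR(f)\subset\bigcup_{a\to a'}\big(N_a\cap f^{-1}(N_{a'})\big).
\end{equation}

By \eqref{general}, there is $r>0$ such that $f_1$ maps $\{\xi\in V_0\colon\dist(\xi,S_j)\le r\}$ into $\{u^*\le j\}$ for every $j$. By \eqref{attract}, $f$ maps this set into the closed $\epsilon_t$-neighborhood of $S_j$, where $\epsilon_t\to0$. By (R3), for each orbit in $CR(f)$ there is $j$ such that the orbit stays within $\epsilon_t$ of $S_j$ and at distance at least $r$ from $S_{j-1}$.

Take a sequence $t\to\infty$ and points $\xi_t\in CR(\Psi_tf_1)$ with a common $j$, such that $\xi_t\to a$ and $\Psi_tf_1(\xi_t)\to a'$. Then $u(a)=u(a')=j$. If $u^*(f_1(a))<j$, then \eqref{attract} would give $a'\in S_{j-1}$. Hence $a\in E$, and the same argument applied to the image points gives $a'\in E$. The $y$-coordinate of $\Psi_tf_1(\xi_t)$ in $O_{q(a)}$ tends to $0$, so $a'$ lies in the closure of $W^u(q(a))$. Since $u(a')=j$, it lies in $W^u(q(a))$. Thus $a\to a'$, and \eqref{boxes} follows by compactness.

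In coordinates centered at the points of $E$, an orbit following a path $(a_n)$ through the boxes satisfies
\begin{equation}\label{rec}
x_{n+1}=\lambda L_{a_n}x_n-a_{n+1},\qquad y_{n+1}=\lambda^{-1}(\bar a_n+L'_{a_n}y_n).
\end{equation}
For each bi-infinite path, \eqref{rec} has exactly one bounded solution. It has size $O(\lambda^{-1})$, so it is an orbit of $f$. Its point at time $0$ depends only on $(a_n)_{n\in\T}$, and does so continuously.

Conversely, $a_0$ and the first coordinates of $x_0$ and $y_0$ determine $(a_n)_{n\in\T}$. Indeed, the first coordinate of $x_0$ gives that of $a_1$ up to $O(\lambda^{-1})$. This determines $a_1$, then the first coordinate of $x_1$, and so on. If $\cF=\cH$, the first coordinate of $y_0$ determines the past in the same way. (When $x$ or $y$ is absent, there is only one possible successor or predecessor, respectively.) These orbits therefore form a copy of the vertex shift on $E$. It contains $CR(f)$ by \eqref{boxes} and (R1). So $B=CR(f)$ is an SFT.

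{\bf Step 5: flexibility.} Let $B_1$ be the part of $B$ in the boxes $N_a$ with $u(a)\le m-15$, and let $B_2$ be the rest. Since $m\ge29$, the boxes meeting $B_2$ have $u(a)\ge15$. In the boxes of the first kind, let $v$ be the last $14$ coordinates of $y$, and put $\mu=\lambda^{-1}$. In those of the second kind, let $v$ be the last $14$ coordinates of $x$, and put $\mu=\lambda$. Let $z$ denote the remaining coordinates. In \eqref{rec}, the recursion for $z$ does not involve $v$, and $v$ is multiplied by $\mu$ and translated.

By Step 4, $z$ is injective on $B\cap N_a$. So $v=\gamma_a(z)$ on this set for a continuous function $\gamma_a$, which we extend to all $z$. Replace the coordinate $v$ by $v-\gamma_a(z)$. For $b\in B\cap N_a$, let $\langle b,v\rangle$ be the point of $N_a$ with coordinates $(z(b),v)$. Then $f\langle b,v\rangle=\langle f(b),\mu v\rangle$ whenever $f\langle b,v\rangle$ lies in the box of $f(b)$.

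Let $G=G^1\sqcup G^2$ be given. The maps $h_b=\mu^{-1}G_b$ are the identity outside a compact set. In each box, extend $z(b)\mapsto h_b$ to a locally constant function $z\mapsto h_z$ on a small neighborhood of $z(B\cap N_a)$. Choose a continuous function $\tau(z)\in[0,\delta]$ with compact support in this neighborhood and equal to $\delta$ on $z(B\cap N_a)$. Put
\[
\theta(z,v)=\big(z,\ \tau(z)\,h_z(v/\tau(z))\big)
\]
where $\tau(z)>0$, and $\theta=\id$ elsewhere. For small $\delta$, this defines an element of $\cF(M)$ close to the identity. Let $g=f\circ\theta$.

By (R2), \eqref{boxes} also holds for $g$. So each bi-infinite $g$-orbit in $CR(g)$ follows a path, and this path is chain recurrent in the vertex shift. The $z$-coordinates of the orbit are bounded and satisfy the same recursion as for $f$. Hence they are the $z$-coordinates of an orbit in $B$. Thus $CR(g)$ consists of points $\langle b,\delta v\rangle$, on which
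\[
g\langle b,\delta v\rangle=\langle f(b),\delta G_b(v)\rangle.
\]
For small $\delta$, this formula also holds for all $(b,v)\in K(G^1)\sqcup K(G^2)$. By (R1), the map $\iota(b,v)=\langle b,\delta v\rangle$ is the required conjugacy.
\end{proof}

We turn to the converse direction, in which the conditions (C1)--(C3) are extracted from a lift. Crossings of the kind used below are a standard tool in proofs of generic shadowing; see \cite{GL}.

\begin{lem}\label{essential}
Let $c$ be a coding with target $W\sqcup B$, and let $f\in\cU_c$. Suppose that $s_1,s_2\colon W\to CR(f)$ are morphisms with disjoint images and $\pi_c^fs_1=\pi_c^fs_2=\id_W$. Then every neighborhood of $f$ contains a non-empty open set of $g\in\cU_c$ for which the restriction $\rho^g\colon(\pi_c^g)^{-1}(W)\to W$ of $\pi_c^g$ is essential.
\end{lem}

\begin{proof}
{\bf Step 1: the open set.} Pass to a higher block presentation of $W$ whose cylinders $[a]$ are small. For each vertex $a$, choose a chart $\chi_a\colon\R^m\to M$ with small image close to $s_1([a])$. We take the images pairwise disjoint, each inside the set of the coding $c$ that contains $s_1([a])$. Let $Q=[-1,1]^m$. For an edge $e=(a,a')$, write $g_e=\chi_{a'}^{-1}g\chi_a$. Left and right refer to the first coordinate $q^1$. Consider the following open condition on $g$.
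\begin{itemize}
\item[(H)] For each edge $e$, there are two disjoint closed intervals $I_{e,0},I_{e,1}\subset[-1,1]$ such that $g_e$ maps each strip $I_{e,i}\times[-1,1]^{m-1}$ into $\R\times(-1,1)^{m-1}$, its left face into $\{q^1<-1\}$, and its right face into $\{q^1>1\}$.
\end{itemize}

For each edge $(a,a')$, the sets $f\chi_a(\R^m)$ and $\chi_{a'}(\R^m)$ lie in a common small ball. If $\cF=\cC$, we therefore obtain (H) by redefining $f$ near disjoint strips. If $\cF=\cH$, choose distinct points $t_{e,i}$ on the first axis in $\Int Q$. By pushing along disjoint short arcs, we make $f$ send $\chi_a(t_{e,i})$ into $\chi_{a'}(\R^m)$. The same then holds for short disjoint intervals $I_{e,i}$ around these points. Next, compose with homeomorphisms compactly supported in the charts that move the images of the left endpoints into $\{q^1<0\}$ and those of the right endpoints into $\{q^1>0\}$. For small $r>0$, the strips $I_{e,i}\times[-r,r]^{m-1}$ are mapped into the charts, with their left and right faces on the corresponding sides. Finally, compose with homeomorphisms compactly supported in the charts that, on the images of the strips, strongly expand $q^1$ and strongly contract the other coordinates. After the last $m-1$ coordinates of the charts are rescaled by $r$, (H) holds.

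This perturbation is as small as we wish, and it does not change $f$ on $s_2(W)$. We make a second perturbation near $s_2(W)$, with its own block presentation and charts, so small that (H) persists. If $\cF=\cH$, we arrange (H) for $g^{-1}$ over $(W,\sigma^{-1})$. If $\cF=\cC$, we let each $g_e$ map a small cube in $Q$ affinely onto $[-2,2]^m$, using disjoint cubes for different edges. By degree theory, all nearby maps then satisfy
\begin{equation}\label{covering}
g\chi_a(Q)\supset\chi_{a'}(Q)\quad\text{for every edge }(a,a')
\end{equation}
in the second set of charts.

Let $g$ belong to the resulting open set, and suppose that $\rho^g$ lifts through $\varphi\colon W'\to W$. We must show that $\varphi$ is a cover. For either set of charts, let
\[
X_\delta=\{(x,q)\in W\times Q^{\T}\colon d(g\chi_{x_n}(q_n),\chi_{x_{n+1}}(q_{n+1}))\le\delta\text{ for all }n\}.
\]
The map $(x,q)\mapsto\chi_{x_0}(q_0)$ is a morphism over $W$ from $CR(X_0)$ to the domain of $\rho^g$. So $X_0$ lifts. By Lemma \ref{persist}, we can fix $\delta>0$ such that $X_\delta$ lifts.

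{\bf Step 2: condition (C1).} We use the first set of charts. A \emph{crossing} is a curve $\gamma\colon[0,1]\to Q$ from the left face to the right face. By (H), for each edge $e$ and each $i$, a crossing has a subcurve that lies in the strip over $I_{e,i}$ and is mapped by $g_e$ to a crossing. For a path $w$ of $n$ edges, let $g_w$ be the corresponding composition of the maps $g_e$. By induction, there are $2^n$ disjoint parameter intervals on which $g_w\gamma$ is a crossing and all intermediate images lie in $Q$. One of these intervals has length at most $2^{-n}$.

Take $\delta'>0$ such that the charts send $2\delta'$-close points of $Q$ to $\delta$-close points. By total boundedness, there is a finite set $\Gamma$ of crossings such that the image of every crossing is within Hausdorff distance $\delta'$ of the image of a member of $\Gamma$. Choose $n$ such that the members of $\Gamma$ map intervals of length at most $2^{-n}$ to sets of diameter less than $\delta'$. For each $\gamma\in\Gamma$ and each path $w$ of $n$ edges, we can then choose a piece $\alpha(\gamma,w)$ of $\gamma$ as above, of diameter less than $\delta'$, and a member $\gamma\cdot w$ of $\Gamma$ that is $\delta'$-close to $g_w(\alpha(\gamma,w))$. If $w'$ is another such path starting where $w$ ends, choose a point $q(\gamma,w,w')\in\alpha(\gamma,w)$ whose image under $g_w$ is within $\delta'$ of $\alpha(\gamma\cdot w,w')$. This image is within $2\delta'$ of every point of $\alpha(\gamma\cdot w,w')$.

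On the finite set of triples $(\gamma,w,k)$ with $0\le k<n$, define
\[
P_x(\gamma,w,k)=
\begin{cases}
(\gamma,w,k+1)&\text{if }k<n-1,\\
(\gamma\cdot w,\ x_1\cdots x_{n+1},\ 0)&\text{if }k=n-1.
\end{cases}
\]
If a point of $CR(S(\Z[P]))$ has the state $(\gamma,w,k)$ at time $t$, then $w$ ends with $x_t\cdots x_{t+n-k}$. Put $w'=x_{t+n-k}\cdots x_{t+2n-k}$, and let $q_t$ be the image of $q(\gamma,w,w')$ along the first $k$ edges of $w$. This defines a morphism $CR(S(\Z[P]))\to X_\delta$ over $W$, which proves (C1).

{\bf Step 3: condition (C2).} If $\cF=\cH$, Step 2 applied to the inverse systems gives a family $P''$ such that the system defined by $i_{n-1}=P''_{\sigma^nx}(i_n)$ lifts. Take $P'_x=P''_{\sigma x}$.

If $\cF=\cC$, use the second set of charts, and let $I$ be a sufficiently dense finite subset of $Q$. By \eqref{covering}, for each edge $e=(a,a')$ and each $q\in I$, there is $P'_e(q)\in I$ with $d(g\chi_a(P'_e(q)),\chi_{a'}(q))\le\delta$. With $P'_x=P'_{(x_0,x_1)}$, we have $S(\Z[P']^*)\subset X_\delta$.

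{\bf Step 4: condition (C3).} We return to the first set of charts. Let $Q_0$ be the union of the left and right faces of $Q$. Define $h_e\colon Q\to Q$ by retracting to the nearest point of the strip over $I_{e,0}$, applying $g_e$, and retracting to the nearest point of $Q$. By (H), $h_e$ preserves each of the two faces. So it induces the identity on $H_*(Q,Q_0)$, which is $\Z$ in degree $1$ and zero otherwise. Moreover, $h_e(q)=g_e(q)$ whenever $h_e(q)\notin Q_0$.

Take a fine triangulation of $(Q,Q_0)$, with relative chain complex $(C_k)$. Iterated subdivision followed by a simplicial approximation of $h_e$ gives a chain endomorphism of $(C_k)$. Assigning to $x$ the endomorphism for $e=(x_0,x_1)$, we get a complex of modules over $W$ whose only non-zero homology is $\one$.

Suppose that a simplex $\tau'\not\subset Q_0$ occurs in the image of a simplex $\tau$. Then for some $q\in\tau$, it is a face of the smallest simplex containing $h_e(q)$. In particular $h_e(q)\notin Q_0$, so $g_e(q)=h_e(q)$ is close to $\tau'$. If the triangulation is fine enough, taking barycenters therefore maps $S(C_k)$ into $X_\delta$. So each $C_k$ is good, and Lemma \ref{euler} shows that $\varphi$ is a cover.
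\end{proof}

It remains to apply the Baire category argument.

\begin{proof}[Proof of Lemma \ref{generic}]
Let $c$ be a coding with target $\Sigma$, and let $\varphi\colon\Sigma'\to\Sigma$ be a morphism of vertex shifts.

If $\varphi$ is a cover, let $\mathcal A(c,\varphi)$ be the set of $g\in\cU_c$ such that $\pi_c^g$ lifts through $\varphi$. It is open by Lemma \ref{coding}(1),(2). To see that it is dense in $\cU_c$, take a flexible $f\in\cU_c$. By Lemma \ref{basic}(2), $\varphi$ pulls back along $\pi_c^f$ to covers of $B_1$ and $B_2$. Lemma \ref{model} gives families $G^1$, $G^2$ such that $K(G^i)\to B_i\to\Sigma$ lifts through $\varphi$. By flexibility and Lemma \ref{coding}(3), there are maps in $\mathcal A(c,\varphi)$ arbitrarily close to $f$. Density now follows from Lemma \ref{flexible}.

For arbitrary $\varphi$ and $k\ge1$, let $\mathcal B(c,\varphi,k)$ be the union of all open sets $\mathcal V\subset\cU_c$ with the following property. There is a coding $c_1$ of mesh less than $1/k$ such that $\mathcal V\subset\cU_{c_1}$ and, for every $g\in\mathcal V$, the conclusion of (S2) holds for $\pi_c^g$, $\varphi$, and $1/k$ with $\beta=\pi_{c_1}^g$. We show that this open set is dense in $\cU_c$.

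Take a flexible $f\in\cU_c$, and present $B=CR(f)$ as a vertex shift with small cylinders. Then $\id_B=\pi_{c_1}^f$ for a coding $c_1$ of mesh less than $1/k$. Put $\psi=\pi_c^f\colon B\to\Sigma$. By Lemma \ref{coding}(2), $\psi\pi_{c_1}^g=\pi_c^g$ for $g$ near $f$. Let $W=B\times_\Sigma\Sigma'$, with projection $\omega\colon W\to B$. Apply Lemma \ref{insert} over each $B_i$ to two copies of $\omega^{-1}(B_i)$. By flexibility and Lemma \ref{coding}(3), there is $f'$ arbitrarily close to $f$ such that $CR(f')$ is identified with $W\sqcup W\sqcup B$ and $\pi_{c_1}^{f'}=\omega\sqcup\omega\sqcup\id$.

Identifying the two copies of $W$ gives a morphism $CR(f')\to W\sqcup B$, which equals $\pi_{c_2}^{f'}$ for some coding $c_2$. For $g$ near $f'$, we have $(\omega\sqcup\id)\pi_{c_2}^g=\pi_{c_1}^g$. Lemma \ref{essential} gives a non-empty open set of such $g$ for which $\pi_{c_2}^g$ restricts to an essential morphism from $U=(\pi_{c_2}^g)^{-1}(W)$ to $W$. This open set lies in $\mathcal B(c,\varphi,k)$, which proves density.

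Add $\cF(M)\setminus\overline{\cU_c}$ to each of the sets $\mathcal A(c,\varphi)$ and $\mathcal B(c,\varphi,k)$. We get countably many open dense subsets of $\cF(M)$; let $\cR(M)$ be their intersection. By Lemma \ref{coding}(1), every $f\in\cR(M)$ satisfies (S1) and (S2) on $CR(f)$. Assertion (2) follows by taking $\Sigma$ and $\Sigma'$ to be single points, since $\beta=\pi_{c_1}^g$ is then essential.
\end{proof}

\section{A remark on periodic orbits and factors}

Properties of the generic systems can now be read off from (S1) and (S2). We give two examples. Recall that the \emph{chain components} of $f$ are the classes of points of $CR(f)$ that are joined to each other by arbitrarily fine chains.

\begin{thm}\label{remark}
Let $\dim M\ge29$ and $f\in\cR(M)$.
\begin{itemize}
\item[(1)] A chain recurrent SFT $\Sigma$ is a factor of $f|_{CR(f)}$ if and only if $\cP(f)\subset\cP(\Sigma)$.
\item[(2)] Every periodic orbit of $f$ is a chain component.
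\end{itemize}
\end{thm}

\begin{proof}
(1) The condition is clearly necessary. For the converse, take an essential morphism $CR(f)\to B$. By Lemmas \ref{onto} and \ref{periods}, $B\times\Sigma\to B$ is a cover. Lemma \ref{transfer} gives a surjective morphism $CR(f)\to B\times\Sigma$, which we project to $\Sigma$.

(2) Let $O$ be a periodic orbit of period $L$, and let $C$ be the chain component containing it. Take $\beta\colon CR(f)\to B$ with fibers of diameter less than $\epsilon$. By (S1), $\beta$ lifts through the cover $B^\circ\sqcup B_{\le L}\to B$ of Lemma \ref{blow}. The lift sends $O$ to an orbit in $B_{\le L}$. This orbit is clopen in $B^\circ\sqcup B_{\le L}$, so the lift sends all of $C$ to it. Hence $\beta(C)=\beta(O)$, and $C$ lies within $\epsilon$ of $O$. Since $\epsilon$ is arbitrary, $C=O$.
\end{proof}

Thus every full shift is a factor of $f|_{CR(f)}$, while no infinite transitive subsystem of $f$ contains a periodic point. In particular, $f$ has no subsystem that is chaotic in the sense of Devaney. In these dimensions, the generic distributional chaos found in \cite{Ka} therefore never comes from a subsystem with Devaney chaos and shadowing, which is the situation studied in \cite{LLT}.

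\begin{thebibliography}{99}

\bibitem{AS} R. Abraham, S. Smale, Nongenericity of $\Omega$-stability. Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 5--8.

\bibitem{A} E. Akin, The general topology of dynamical systems. Graduate Studies in Mathematics 1, Amer. Math. Soc., 1993.

\bibitem{AGW} E. Akin, E. Glasner, B. Weiss, Generically there is but one self homeomorphism of the Cantor set. Trans. Amer. Math. Soc. 360 (2008), 3613--3630.

\bibitem{AHK} E. Akin, M. Hurley, J.A. Kennedy, Dynamics of topologically generic homeomorphisms. Mem. Amer. Math. Soc. 164 (2003), no. 783.

\bibitem{BD} N.C. Bernardes Jr., U.B. Darji, Graph theoretic structure of maps of the Cantor space. Adv. Math. 231 (2012), 1655--1680.

\bibitem{Bor} K. Borsuk, Theory of retracts. PWN, Warsaw, 1967.

\bibitem{Boy} M. Boyle, Lower entropy factors of sofic systems. Ergodic Theory Dynam. Systems 3 (1983), 541--557.

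\bibitem{Br} M. Brown, A proof of the generalized Schoenflies theorem. Bull. Amer. Math. Soc. 66 (1960), 74--76.

\bibitem{Co} E.H. Connell, Approximating stable homeomorphisms by piecewise linear ones. Ann. of Math. 78 (1963), 326--338.

\bibitem{Do} M. Doucha, Strong topological Rokhlin property, shadowing, and symbolic dynamics of countable groups. arXiv:2211.08145.

\bibitem{DMT} M. Doucha, J. Melleray, T. Tsankov, Dense and comeager conjugacy classes in zero-dimensional dynamics. arXiv:2507.05474.

\bibitem{EK} R.D. Edwards, R.C. Kirby, Deformations of spaces of imbeddings. Ann. of Math. 93 (1971), 63--88.

\bibitem{GM} C. Good, J. Meddaugh, Shifts of finite type as fundamental objects in the theory of shadowing. Invent. Math. 220 (2020), 715--736.

\bibitem{GL} P.-A. Guih\'eneuf, T. Lefeuvre, On the genericity of the shadowing property for conservative homeomorphisms. Proc. Amer. Math. Soc. 146 (2018), 4225--4237.

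\bibitem{Hoc} M. Hochman, Genericity in topological dynamics. Ergodic Theory Dynam. Systems 28 (2008), 125--165.

\bibitem{Hor} L. Hornischer, Universal analog computation: Fra\"iss\'e limits of dynamical systems. arXiv:2510.10184.

\bibitem{IS} T. Irwin, S. Solecki, Projective Fra\"iss\'e limits and the pseudo-arc. Trans. Amer. Math. Soc. 358 (2006), 3077--3096.

\bibitem{Ka} N. Kawaguchi, On $C^0$-genericity of distributional chaos. arXiv:2011.05641.

\bibitem{KR} A.S. Kechris, C. Rosendal, Turbulence, amalgamation, and generic automorphisms of homogeneous structures. Proc. Lond. Math. Soc. 94 (2007), 302--350.

\bibitem{Ki} R.C. Kirby, Stable homeomorphisms and the annulus conjecture. Ann. of Math. 89 (1969), 575--582.

\bibitem{KOU} P. Krupski, K. Omiljanowski, K. Ungeheuer, Chain recurrent sets of generic mappings on compact spaces. Topology Appl. 202 (2016), 251--268.

\bibitem{LLT} J. Li, J. Li, S. Tu, Devaney chaos plus shadowing implies distributional chaos. Chaos 26 (2016), 093103.

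\bibitem{LM} D. Lind, B. Marcus, An introduction to symbolic dynamics and coding. Cambridge University Press, 1995.

\bibitem{MO} M. Mazur, P. Oprocha, S-limit shadowing is $C^0$-dense. J. Math. Anal. Appl. 408 (2013), 465--475.

\bibitem{O} R. Oliver, Fixed-point sets of group actions on finite acyclic complexes. Comment. Math. Helv. 50 (1975), 155--177.

\bibitem{Pa} R.S. Palais, Extending diffeomorphisms. Proc. Amer. Math. Soc. 11 (1960), 274--277.

\bibitem{PP} S.Yu. Pilyugin, O.B. Plamenevskaya, Shadowing is generic. Topology Appl. 97 (1999), 253--266.

\bibitem{SS} M. Shub, D. Sullivan, Homology theory and dynamical systems. Topology 14 (1975), 109--132.

\bibitem{Si} C.P. Simon, Instability in $\mathrm{Diff}^r(T^3)$ and the nongenericity of rational zeta functions. Trans. Amer. Math. Soc. 174 (1972), 217--242.

\bibitem{T} R.W. Thomason, The classification of triangulated subcategories. Compositio Math. 105 (1997), 1--27.

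\bibitem{Y} K. Yano, A remark on the topological entropy of homeomorphisms. Invent. Math. 59 (1980), 215--220.

\end{thebibliography}

\end{document}
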